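\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\setlist[enumerate]{label={\normalfont(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mainresult}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{challenge}{Challenge}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\se}{\subseteq}
\newcommand{\sm}{\smallsetminus}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bp}{\bar p}

\title[A Tutte-type decomposition for every connectivity]{A Tutte-type canonical decomposition\\ for every connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$k$-connected, Tutte decomposition, canonical, mixed-separation, wheel, unbreakable, cactus}
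\subjclass[2020]{05C40, 05C75}

\begin{document}

\begin{abstract}
For every $k$, we decompose every finite $k$-connected graph, explicitly and canonically, along separators of order exactly~$k$. Each part is a wheel of small bags, an inflated $K_{k,m}$, a graph on at most $4k$ vertices, or a graph in which every $k$-separation has a side with at most $k$ vertices. For $k\ge3$, a second canonical step lowers the last bound to $k-2$ for odd $k$ and to $k-3$ for even~$k$, which is optimal for our separators. Tutte-type decompositions were previously known for $k\le4$.

As an application, we reduce the error in the approximate cactus-decomposition of $k$-connected graphs, due to Bourneuf, Carmesin, Kurkofka and Planken, from $2^{k^{O(1)}}$ to~$7k$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{problem}[{after \cite[Problem~1.1]{KP}}]\label{prob}
Given any $k$, find an explicit canonical rule that cuts $k$-connected graphs at `separators' of order $k$ and leaves only pieces that are essentially $(k+1)$-connected or `basic'.
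\end{problem}

The block decomposition settles $k=1$, and Tutte's theorem \cite{T} settles $k=2$. The case $k=3$ is due to Carmesin and Kurkofka \cite{CK}, following a non-canonical decomposition by Grohe~\cite{G}. Kurkofka and Planken \cite{KP} settled $k=4$. Their tetra-separations cut a 4-connected graph into torsos that are quasi-5-connected, cycles of torsos on at most five vertices, generalised double-wheels, or $K_{4,m}$'s with extra edges in the side of size four.

For general $k$, the strongest result we know of is the approximate cactus-decomposition of Bourneuf, Carmesin, Kurkofka and Planken \cite{BCKP}. It represents every $k$-separation up to an error of $2^{k^{O(1)}}$ vertices, and its underlying tree comes from choosing a maximal nested set of separations.

Here we solve Problem~\ref{prob} for finite graphs and all~$k$. We also determine how close to $(k+1)$-connected the pieces can be made, and we make the error in the cactus-decomposition linear.\medskip

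\noindent\textbf{Background.}
The solutions for $k=2,3,4$ share a recipe: fix a class of separations, cut along those members that no other member crosses, and classify the torsos. Two obstacles appear for larger~$k$.

\begin{challenge}\label{ch1}
Let $R,R'$ be disjoint $r$-sets joined by all possible edges, and suppose that $k$-separators can use $R$ and $R'$ interchangeably. A separator that uses $R$ may then cross an otherwise distant separator that uses~$R'$. For $r=1$, the remedy of \cite{CK,KP} is to put the $R$--$R'$ edge into both separators. For $r\ge2$ this would trade $r$ vertices for $r^2$ edges.
\end{challenge}

\begin{challenge}\label{ch2}
In a long cylinder, $k$-separators can be deformed locally. They cross in many ways, although the graph is shaped like a path. In \cite[\S1.1]{BCKP}, such cylinders are identified as an obstacle to extending tetra-separations to all~$k$.
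\end{challenge}

\noindent\textbf{Decomposing $k$-connected graphs.}
Let $G$ be a finite $k$-connected graph with vertex-set~$V$.\smallskip

\textbf{Ad Challenge~\ref{ch1}.}
We charge the edges of a separator only for their matching number. A \emph{mixed-separation} is a pair $(P,Q)$ of disjoint non-empty vertex-sets, its \emph{sides}. (In \cite{KP} it would be written as $(V\sm Q,V\sm P)$.) It is a \emph{matched $k$-separation} if some matching $M$ of $P$--$Q$ edges covers the ends of all $P$--$Q$ edges and
\[|V\sm(P\cup Q)|+|M|=k.\]
If there are no $P$--$Q$ edges, it is an ordinary \emph{$k$-separation}. Tetra-separations are matched 4-separations in which every $P$--$Q$ edge lies in~$M$.\smallskip

\textbf{Ad Challenge~\ref{ch2}.}
We discard a separation only if it is crossed with four non-empty corners, and we resolve the other crossings by comparing sizes. A \emph{fragment} is a side $X$ of a $k$-separation; the other side is denoted by~$X^*$. Two fragments $X,Y$ \emph{cross fully} if each of $X,X^*$ meets each of $Y,Y^*$. A fragment $X$ is \emph{firm} if no fragment crosses it fully, and \emph{broad} if $|X|,|X^*|>k$. Let $\cF$ be the set of broad firm fragments. For $X,Y\in\cF$ put
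\[X\preceq Y\;:\Leftrightarrow\;X\cap Y^*=\emptyset\text{ and }|X|\le|Y|,\qquad\qquad X^+:=\bigcup\,\{\,Y\in\cF:Y\preceq X\,\}.\]
We cut $G$ along
\[\Sigma(G):=\{\,(X^+,(X^*)^+):X\in\cF\,\}.\]

The outcomes use the following terms. A graph is \emph{$(q,k)$-unbreakable} if every separation of order at most $k$ has a side with at most $q$ vertices. A graph $H$ is a \emph{$k$-wheel} if, for some $\ell\ge1$, it has a set $Z$ of $k-2\ell$ vertices such that $H-Z$ has a cycle-decomposition in which all adhesion-sets have size $\ell$ and every bag has at most $k$ interior vertices. It is an \emph{inflated $K_{k,m}$} if it has a set $Z$ of $k$ vertices such that each of the $m$ components of $H-Z$ has at most $k$ vertices. Cycle-decompositions, mixed-tree-decompositions and torsos are defined in Section~\ref{sec:terms}.

\begin{mainresult}\label{main}
Let $k\ge1$ and let $G$ be a finite $k$-connected graph. Then $\Sigma(G)$ is a nested set of matched $k$-separations, and so defines a mixed-tree-decomposition $\cT(G)$. Every torso $\tau$ of $\cT(G)$ is $k$-connected or a $K_k$, and at least one of the following holds:
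\begin{enumerate}
\item $\tau$ is $(k,k)$-unbreakable;
\item $\tau$ is a $k$-wheel;
\item $\tau$ is an inflated $K_{k,m}$;
\item $\tau$ has at most $4k$ vertices.
\end{enumerate}
\end{mainresult}

\begin{remark}
No choices enter the definition of $\Sigma(G)$. So every isomorphism $G\to G'$ carries $\Sigma(G)$ to $\Sigma(G')$ and $\cT(G)$ to $\cT(G')$; that is, the decomposition is canonical.
\end{remark}

\noindent\textbf{The optimal relaxation of $(k+1)$-connectivity.}
One further step, applied to the torsos of type~(i), achieves the best possible bound. For $k\ge3$, let $q_k:=k-2$ if $k$ is odd and $q_k:=k-3$ if $k$ is even.

\begin{mainresult}\label{sharp}
Let $k\ge3$.
\begin{enumerate}
\item Every $k$-connected $(k,k)$-unbreakable graph on more than $4k$ vertices has an explicit canonical star-shaped mixed-tree-decomposition along matched $k$-separations, whose central torso is $(q_k,k)$-unbreakable and whose other torsos have at most $2k$ vertices.
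\item There are arbitrarily large $k$-connected graphs that are not $(q_k-1,k)$-unbreakable, are neither $k$-wheels nor inflated $K_{k,m}$'s, and have no non-empty automorphism-invariant nested set of matched $k$-separations.
\end{enumerate}
\end{mainresult}

A $k$-connected graph is quasi-$(k+1)$-connected exactly when it is $(1,k)$-unbreakable. As $q_3=q_4=1$, we recover the quasi-4- and quasi-5-connected outcomes of \cite{CK,KP}. By~(ii), matched $k$-separations cannot deliver the literal analogue of these outcomes for any $k\ge5$.\medskip

\noindent\textbf{Comparison to earlier decompositions.}
The case $q=0$ of \cite[Theorem~1.2]{BCKP} is the following statement with $2^{k^{O(1)}}$ in place of~$7k$. The terms are explained in Section~\ref{sec:cactus}.

\begin{mainresult}\label{cactus}
Every finite $k$-connected graph has a cactus-decomposition that displays only separations of order at most $k$, such that every $k$-separation has edit-distance at most $7k$ from a displayed separation.
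\end{mainresult}

Some features of the earlier results are not covered here. For $k\le4$, the basic pieces in \cite{T,CK,KP} are described more finely than in (ii)--(iv) of Theorem~\ref{main}, and \cite{KP} allows infinite graphs. The theorem of \cite{BCKP} also applies to graphs that are only $(q,k-1)$-unbreakable. We do not claim that the cactus in Theorem~\ref{cactus} is canonical.

\subsection{Overview of the proof}
If $X\preceq Y$, then at most $k/2$ vertices of $X$ lie outside~$Y$. A broad fragment cannot be used up by two such losses, and this implies that
\begin{equation}\textit{$\preceq$ is transitive, and $\Sigma(G)$ is nested.}\end{equation}
(See Key Lemma~\ref{nested}.) Now let $\tau$ be a torso with a $k$-separation whose sides both have more than $k$ vertices. This lifts to a broad fragment of $G$ which cannot be firm. A full crossing arranges $G$ as a flower with four petals. Counting shows that
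\begin{equation}\textit{a fragment that fully crosses a petal refines the flower.}\end{equation}
(See Key Lemma~\ref{refine}.) So we may assume that all petals are firm, and then $\Sigma(G)$ cuts off the large ones. Conversely,
\begin{equation}\textit{each side cut off from $\tau$ lies in the closed neighbourhood of one petal.}\end{equation}
(See Lemma~\ref{locate}.) Pushing the links of the flower out of these sides yields the cycle-decomposition of~$\tau$, unless $\tau$ is small.\medskip

\noindent\textbf{More related work.}
Mixed-tree-decompositions, their torsos and the idea of interlacing come from \cite{CK,KP}. Our flowers are the wheels of Cohen, Di Battista, Kanevsky and Tamassia \cite{CDKT} and of Pettie and Yin~\cite{PY}. The latter classify how two minimum separators interact; a full crossing corresponds to their `wheel type', and Challenge~\ref{ch1} to their `crossing matching type'. Refining flowers until they are maximal is a method from matroid theory \cite{OSW,CW}. Setting aside only those separations that are crossed with substantial corners, and showing that three such separations cross cyclically, are both steps in \cite{BCKP}. The relation $\preceq$ resembles the almost-inclusion order of Scott and Swarup~\cite{SS}, and Vatshelle \cite{V} measures cuts by matchings. The proof of Theorem~\ref{sharp}(i) is in the spirit of Grohe's treatment of $k=3$~\cite{G}. Canonical trees that distinguish the highly connected parts of a graph, without classifying the torsos, exist for all $k$ \cite{DK,CDHS}.\medskip

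\noindent\textbf{Organisation of the paper.}
Section~\ref{sec:terms} fixes terminology. Section~\ref{sec:proof} derives Theorem~\ref{main} from key lemmas, which are proved in Sections \ref{sec:cross}--\ref{sec:wheels}. Section~\ref{sec:second} proves Theorem~\ref{sharp}(i), and Section~\ref{sec:cactus} proves Theorem~\ref{cactus}. The examples for Theorem~\ref{sharp}(ii) are in the appendix.

\section{Essential terminology}\label{sec:terms}

All graphs are finite and simple. Throughout, $G$ is a $k$-connected graph with vertex-set~$V$.

\subsection{Fragments}
For $X\se V$, let $N(X)$ be the set of neighbours of $X$ outside~$X$. Put $N[X]:=X\cup N(X)$ and $X^*:=V\sm N[X]$. If $X$ and $X^*$ are non-empty, then $|N(X)|\ge k$, with equality exactly when $X$ is a fragment. In that case $N(X^*)=N(X)$ and $X^{**}=X$. A fragment $X$ \emph{splits} a set $R$ if $R$ meets both $X$ and~$X^*$. So $Y$ is firm if and only if no fragment splits both $Y$ and~$Y^*$.

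\subsection{Stars, mixed-tree-decompositions and torsos}
Write $(P,Q)\le(P',Q')$ if $P\se P'$ and $Q\supseteq Q'$. Two mixed-separations are \emph{nested} if they become comparable after possibly swapping the sides of one of them. A \emph{star} is a set $\sigma=\{(P_i,Q_i):i\in[m]\}$ with $P_i\se Q_j$ for all $i\ne j$. The sets $P_i$ are then disjoint.

We use the following standard fact; see \cite[\S2.2]{KP}. Let $\Sigma$ be a nested set of mixed-separations that is closed under swapping sides. Then there is a tree $T$, unique up to isomorphism, with an order-preserving bijection from its oriented edges to~$\Sigma$. The edges pointing to a node give a star $\sigma=\{(P_i,Q_i):i\in[m]\}$, and
\begin{equation}\label{splitting}
\text{every $(P,Q)\in\Sigma$ satisfies $P\se P_i$ or $Q\se P_i$ for some $i$.}
\end{equation}
These stars are the \emph{splitting stars} of~$\Sigma$. The tree $T$ with the bags $V_\sigma:=V\sm\bigcup_iP_i$ is the \emph{mixed-tree-decomposition} defined by~$\Sigma$.

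Now let $\sigma$ be any star of matched $k$-separations $(P_i,Q_i)$, with matchings~$M_i$. For $i\ne j$ put $\partial_{ij}:=P_i\cap N(P_j)$.

\begin{lemma}\label{ports}
$M_i$ matches $\partial_{ij}$ onto $\partial_{ji}$. In particular, for fixed $i$ the sets $\partial_{ij}$ are disjoint.
\end{lemma}
\begin{proof}
Since $P_j\se Q_i$, the matching $M_i$ matches $\partial_{ji}$ into $\partial_{ij}$. Likewise $M_j$ matches $\partial_{ij}$ into $\partial_{ji}$. So the two sets have equal size.
\end{proof}

Let $K_i$ be the union of $V\sm(P_i\cup Q_i)$ and $N(P_i)\cap Q_i$. Then $|K_i|=k$ and $N(P_i)\se K_i$, and $K_i\sm V_\sigma=\bigcup_{j\ne i}\partial_{ji}$. To form the \emph{torso} of~$\sigma$, take the union of $G[V_\sigma]$ with complete graphs on the sets $K_i$, and identify $\partial_{ij}$ with $\partial_{ji}$ along a bijection for all $i<j$. Before the identification, the vertices of $\partial_{ji}$ lie in the clique $K_i$ only. So up to isomorphism the torso does not depend on the bijections. If all $P_i$--$Q_i$ edges lie in $M_i$ for all~$i$, this is the compressed-torso of~\cite{KP}.

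\subsection{Cycle-decompositions}
A \emph{cycle-decomposition} of a graph consists of a cycle $O$ and a subpath $O_v\se O$ for each vertex~$v$, such that adjacent vertices receive intersecting paths. The \emph{bag} of a node of $O$, and the \emph{adhesion-set} of an edge of $O$, consist of the vertices whose paths contain that node or edge. A vertex $v$ of a bag is \emph{interior} if $O_v$ has no edge.

\section{Proof of Theorem~\ref{main} and a strengthening}\label{sec:proof}

Key Lemma~\ref{nested} will show that $\Sigma(G)$ is a nested set of matched $k$-separations whose sides are fragments. The outcome at a node depends on two properties of its star.

\begin{definition}
Let $\sigma=\{(P_i,Q_i):i\in[m]\}$ be a splitting star of $\Sigma(G)$.
\begin{itemize}
\item A broad fragment $Y$ \emph{interlaces} $\sigma$ if, for all $i$, it does not split $P_i$ and both $Y\sm P_i$ and $Y^*\sm P_i$ have more than $k$ vertices.
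\item $\sigma$ is \emph{narrow} if $|V\sm P_i|\le4k$ for some $i$, or $|V\sm(P_i\cup P_j)|\le3k$ for some $i,j$.
\item A \emph{trimming} of $\sigma$ is a family of pairwise non-adjacent fragments $X_i$ with $Q_i^*\se X_i\se P_i$.
\end{itemize}
\end{definition}

\begin{theorem}[Strengthening of Theorem~\ref{main}]\label{strong}
Let $\sigma$ be a splitting star of $\Sigma(G)$ with torso~$\tau$.
\begin{enumerate}
\item If no fragment interlaces $\sigma$, then $\tau$ is $(k,k)$-unbreakable.
\item If $\sigma$ is narrow, then $|\tau|\le4k$.
\item If $\sigma$ is interlaced and not narrow, then $\tau$ is a $k$-wheel or an inflated $K_{k,m}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assertion (i) follows from Key Lemma~\ref{torso}(ii) and~(iii), and assertion (ii) from Key Lemma~\ref{torso}(iv).

For (iii), take the sets $X_i$ and $K_i'$ of Key Lemma~\ref{torso}(i). We have $Q_i^*\se P_i$ by Key Lemma~\ref{nested}, and $\partial_{ij}\se N(Q_i)$; so $Q_i^*\se X_i$. Thus $X_i$ and $X_i^*\supseteq P_i^*$ are non-empty, which forces $N(X_i)=K_i'$. Hence the $X_i$ form a trimming. Key Lemma~\ref{cycle} provides a set $Z$ of $k-2\ell$ vertices and a cycle-decomposition of $G-\bigcup_iX_i-Z$ with adhesion-sets of size $\ell$ and at most $k$ interior vertices per bag. Each $K_i'\sm Z$ lies in a bag, so this is also a cycle-decomposition of $\tau-Z$. If $\ell\ge1$, then $\tau$ is a $k$-wheel. If $\ell=0$, then every component of $\tau-Z$ consists of interior vertices of one bag, so $\tau$ is an inflated $K_{k,m}$.
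\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Key Lemma~\ref{nested}, Key Lemma~\ref{torso}(ii) and Theorem~\ref{strong}.
\end{proof}

\section{How firm fragments cross}\label{sec:cross}

The goal of this section is Key Lemma~\ref{nested}. The first three lemmas are folklore.

\begin{lemma}[Corner Lemma]\label{corner}
Let $X,Y$ be fragments.
\begin{enumerate}
\item If $X$ meets $Y$, then $|N(X)\cap Y^*|\le|N(Y)\cap X|$.
\item If moreover $X^*$ meets $Y^*$, then equality holds.
\item If $Y$ splits $X$, then $|N(Y)\cap X^*|\le k/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $N(X\cap Y)$ has at least $k$ vertices and lies in $(N(X)\sm Y^*)\cup(N(Y)\cap X)$. This gives~(i). For (ii), apply (i) to $Y^*,X^*$ as well. In (iii), part (i) bounds $|N(Y)\cap X^*|$ by both $|N(X)\cap Y|$ and $|N(X)\cap Y^*|$.
\end{proof}

\begin{lemma}[Union Lemma]\label{union}
Let $F_0,\dots,F_t$ be fragments that all meet $F_0$ and all avoid a set $R$ of more than $k$ vertices. Then $\bigcup_iF_i$ is a fragment. In particular, $\bigcap_iF_i^*\ne\emptyset$.
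\end{lemma}
\begin{proof}
By induction we may assume $t=1$. The function $X\mapsto|N(X)|$ is submodular and $|N(F_0\cap F_1)|\ge k$, so $|N(F_0\cup F_1)|\le k$. Hence $R$ meets $(F_0\cup F_1)^*=F_0^*\cap F_1^*$.
\end{proof}

\begin{lemma}\label{hall}
If $P$ is a fragment and $R\se N(P)$, then $|N(R)\cap P|\ge\min\{|R|,|P|\}$.
\end{lemma}
\begin{proof}
Let $R':=N(R)\cap P$. If $R'\ne P$, then $P\sm R'$ has at least $k$ neighbours, and they lie in $(N(P)\sm R)\cup R'$.
\end{proof}

Since $|X|+|X^*|$ is the same for all fragments, $X\preceq Y$ is equivalent to $Y^*\preceq X^*$.

\begin{lemma}\label{order}
Let $X,Y,W\in\cF$.
\begin{enumerate}
\item If $X\cap Y^*=\emptyset\ne X^*\cap Y$, then $|X|<|Y|$.
\item If $X\preceq Y$, then $|X\sm Y|\le k/2$.
\item One of $X,X^*$ is $\preceq$-comparable with one of $Y,Y^*$.
\item If $X\preceq Y\preceq W$, then $X\preceq W$.
\end{enumerate}
\end{lemma}
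\begin{proof}
(i) and (ii). Assume $X\cap Y^*=\emptyset$. As $|X|,|Y^*|>k$, both $X\cap Y$ and $X^*\cap Y^*$ are non-empty. By the Corner Lemma,
\[a:=|X\sm Y|=|N(Y)\cap X|=|N(X)\cap Y^*|.\]
Put $c:=|N(X)\cap Y|$. Then $a+c\le k$ and $|Y|-|X|=c-a+|X^*\cap Y|$. If $X^*$ meets $Y$, then $a\le c$ by the Corner Lemma for $Y,X^*$, and (i) follows. If $X^*$ avoids $Y$ and $|X|\le|Y|$, then again $a\le c$. In both cases $a\le k/2$.

(iii). As $X$ is firm, we may assume $X\cap Y^*=\emptyset$. If $|X|\le|Y|$, then $X\preceq Y$. Otherwise $X^*\cap Y=\emptyset$ by~(i), and $Y\preceq X$.

(iv). By (ii) we have $|X\sm W|\le k<|X|$, so $X$ meets~$W$. In the same way, $W^*\preceq Y^*\preceq X^*$ shows that $W^*$ meets~$X^*$. If $X$ met $W^*$, firmness would give $W\cap X^*=\emptyset$, and (i) would give $|W|<|X|$. But $|X|\le|Y|\le|W|$.
\end{proof}

\begin{keylemma}\label{nested}
$\Sigma(G)$ is a nested set of matched $k$-separations. For every $(P,Q)\in\Sigma(G)$, both $P$ and $Q$ are firm fragments with more than $k$ vertices; moreover $Q^*\se P$ and $|P\sm Q^*|\le k$.
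\end{keylemma}
\begin{proof}
Let $X\in\cF$, and put $P:=X^+\supseteq X$ and $Q:=(X^*)^+\supseteq X^*$. If $Y\preceq X$ and $W\preceq X^*$, then $Y\preceq X\preceq W^*$, so $Y\cap W=\emptyset$ by transitivity. Thus $P$ and $Q$ are disjoint. Transitivity also shows that $X\preceq Y$ implies $(X^+,(X^*)^+)\le(Y^+,(Y^*)^+)$. So $\Sigma(G)$ is nested by Lemma~\ref{order}(iii).

Every $Y\preceq X$ meets $X$ and avoids~$X^*$. By the Union Lemma $P$ is a fragment, and similarly so is~$Q$. We have $Q^*\se X\se P$ and $P\sm Q^*\se N(Q)$.

\emph{$(P,Q)$ is matched.} The set $S:=V\sm(P\cup Q)$ lies in $N(X)=N(X^*)$, and hence in both $N(P)$ and $N(Q)$. So $N(P)\cap Q$ and $N(Q)\cap P$ both have size $k-|S|$. By Lemma~\ref{hall} and Hall's theorem, there is a perfect matching between them.

\emph{$P$ is firm.} Suppose that a fragment $D$ splits both $P$ and~$P^*$. For every $Y\preceq X$, it then splits $Y^*\supseteq P^*$. So it does not split $Y$, and $|N(D)\cap Y|\le k/2$ by the Corner Lemma. In particular we may assume that $X$ avoids~$D^*$. Some $Y\preceq X$ meets $D^*$, and therefore avoids~$D$. Now $Y\cap X\se N(D)$, so $|Y|\le|Y\cap N(D)|+|Y\sm X|\le k$. This is impossible as $Y$ is broad. By symmetry, $Q$ is firm too.
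\end{proof}

\section{Torsos and lifts}\label{sec:torsos}

\begin{keylemma}\label{torso}
Let $\sigma=\{(P_i,Q_i):i\in[m]\}$ be a star of matched $k$-separations with torso~$\tau$. Put $X_i:=P_i\sm\bigcup_{j<i}\partial_{ij}$.
\begin{enumerate}
\item The sets $X_i$ are pairwise non-adjacent, and $\tau$ arises from $G-\bigcup_iX_i$ by completing, for each~$i$, a $k$-set $K_i'\supseteq N(X_i)$ to a clique.
\item $\tau$ is $k$-connected or a $K_k$.
\item For every $k$-separation $(W,W')$ of $\tau$ there is a fragment $Y$ of $G$ with $W\se Y$ and $W'\se Y^*$ that splits no $P_i$ and satisfies $|Y\sm P_i|\ge|W|$ and $|Y^*\sm P_i|\ge|W'|$ for all~$i$.
\item $|\tau|\le|V\sm P_i|$ and $|\tau|\le|V\sm(P_i\cup P_j)|+k$ for all $i,j$.
\end{enumerate}
\end{keylemma}
\begin{proof}
(i). For $j<i$, let the vertices of $\partial_{ij}$ represent the vertices obtained by identifying $\partial_{ij}$ with $\partial_{ji}$. Note that $\partial_{ji}\se X_j$ by Lemma~\ref{ports}. Then $V(\tau)=V\sm\bigcup_iX_i$, and $K_i$ becomes
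\[K_i':=(K_i\cap V_\sigma)\cup\bigcup_{j<i}\partial_{ij}\cup\bigcup_{j>i}\partial_{ji}.\]
Every $P_i$--$P_j$ edge runs between $\partial_{ij}$ and $\partial_{ji}$, so $N(X_i)\se K_i'$. For the same reason, every edge of $G-\bigcup_jX_j$ with an end in $P_i$ has both ends in~$K_i'$. This proves~(i).

(ii) and (iii). Let $W,W'$ be disjoint non-empty sets that are non-adjacent in~$\tau$. Each clique $K_i'$ avoids one of them. Add $X_i$ to $W$ if $K_i'$ avoids $W'$, and to $W'$ otherwise. The resulting sets $Y\supseteq W$ and $Y'\supseteq W'$ are non-adjacent in $G$, and $V\sm(Y\cup Y')=V(\tau)\sm(W\cup W')$. So this set has at least $k$ vertices. As $\tau$ equals $G$ or contains a $K_k$, we obtain~(ii).

If it has exactly $k$ vertices, then $Y$ is a fragment with $Y^*=Y'$. It does not split $P_i\se X_i\cup K_i'$. Each $v\in W\cap P_i$ lies in some $\partial_{ij}$ with $j<i$. Its partner under $M_i$ lies in $X_j$ and is adjacent to~$v$, so it lies in $Y\sm(W\cup P_i)$. Hence $|Y\sm P_i|\ge|W|$. The same argument applies to~$W'$.

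(iv). We may renumber $\sigma$ so that any given members come first. Now use $X_1=P_1$ and $|P_2\sm X_2|\le k$.
\end{proof}

\section{Flowers}\label{sec:flowers}

\begin{definition}
A \emph{flower} is a partition of $V$ into a \emph{centre} $Z$, \emph{links} $L_j$ and non-empty \emph{petals} $C_j$, where $j\in\Z_n$ and $n\ge4$, with two properties. All links have the same size $\ell\ge0$, where $|Z|=k-2\ell$. Every edge of $G-Z$ lies within some set $L_j\cup C_j\cup L_{j+1}$.

The flower is \emph{saturated} if all its petals are firm. Its \emph{arcs} are the sets
\[D(a,b):=C_a\cup L_{a+1}\cup C_{a+1}\cup\dots\cup L_{b-1}\cup C_{b-1}\qquad(a\ne b).\]
\end{definition}

By $k$-connectivity, $D(a,b)$ is a fragment with neighbourhood $Z\cup L_a\cup L_b$, and $D(a,b)^*=D(b,a)$. We may \emph{merge} an arc into one petal as long as at least four petals remain. If $X$ and $Y$ cross fully, then the four intersections of $X$ or $X^*$ with $Y$ or $Y^*$ are the petals of a flower with centre $N(X)\cap N(Y)$; its links have equal size by Lemma~\ref{corner}(ii).

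\begin{observation}\label{linear}
Let $R\se N[D(a,c)]$. Then $R\se N[C]$ for some petal $C$, or $R$ has vertices both before and after some link $L_b$ in the sequence $L_a,C_a,\dots,C_{c-1},L_c$.\qed
\end{observation}

When a fragment $P$ is fixed, we write $p(R)$, $\bp(R)$ and $s(R)$ for the number of vertices of $R$ in $P$, $P^*$ and $N(P)$, respectively. For every fragment $D$, the Corner Lemma says:
\begin{align}
s(D)&\le\bp(N(D))&&\text{if $P^*$ meets $D^*$;}\label{ineq}\\
s(D)&=\bp(N(D))&&\text{if $P^*$ meets $D^*$ and $P$ meets $D$.}\label{eq}
\end{align}
The same holds with $P,p$ and $P^*,\bp$ interchanged.

\begin{lemma}[Convexity Lemma]\label{convex}
Let a link $L$ divide an arc $E$ into arcs $D$ and~$D'$. If a fragment $P$ meets both $D$ and $D'$, and $P^*$ meets $E^*$, then $L\se P$ and $Z\cap P^*=\emptyset$.
\end{lemma}
\begin{proof}
Substituting \eqref{eq} for $D$, $D'$ and $E$ into $s(D)+s(L)+s(D')=s(E)$ gives $\bp(Z)+2\bp(L)+s(L)=0$.
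\end{proof}

\begin{keylemma}\label{refine}
If a fragment $P$ fully crosses a petal $C$ of a flower, then $Z\se N(P)$, and one of the two links at $C$ lies in $P$ while the other lies in~$P^*$. Consequently, if a fragment $Y$ is not firm, then $Y$ and $Y^*$ are arcs of a saturated flower and contain at least two petals each.
\end{keylemma}
\begin{proof}
After merging we have $n=4$ and $C=C_4$. So $N(C)=Z\cup L_1\cup L_4$, and $C^*$ is the union of $F:=C_1\cup L_2\cup C_2$ and $F':=C_2\cup L_3\cup C_3$. By \eqref{eq},
\[p(N(C))=s(C^*)=\bp(N(C)).\]
Put $e:=s(C_3)+s(L_4)$ and $e':=s(C_1)+s(L_1)$. We claim that $e=0$ or $e'=0$.

Suppose that both are positive. If $P$ meets $F$, then subtracting \eqref{eq} for $F$ from \eqref{eq} for $C^*$ gives $s(L_3)+s(C_3)=\bp(L_4)-\bp(L_3)$. As $|L_3|=|L_4|$, this rearranges to
\begin{equation}\label{shift}p(L_3)=p(L_4)+e.\end{equation}
In particular, $P$ meets $L_3\se F'$. Symmetrically, if $P$ meets $F'$ then it meets~$F$. Since $P$ meets $C^*$, it therefore meets $F$, and \eqref{shift} holds. The same argument for $P^*$ gives $\bp(L_3)=\bp(L_4)+e$. Adding the two equations yields $\ell\ge\ell-s(L_4)+2e>\ell$, a contradiction.

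By symmetry, let $e=0$. Choose a component of $G[C_3]$. It avoids $N(P)$, so it lies in $P^*$, say. By $k$-connectivity its neighbourhood is all of $Z\cup L_3\cup L_4$. Hence $p(Z)=0$ and $L_4\se P^*$. Now
\[\ell\ge p(L_1)=p(N(C))=\bp(N(C))\ge\ell+\bp(Z),\]
so $L_1\se P$ and $Z\se N(P)$. This proves the first assertion.

By \eqref{eq} we also have $s(C)=\ell$. So in the original flower we may replace $C$ with the petals $C\cap P^*$ and $C\cap P$ and the link $C\cap N(P)$ between them. For the second assertion, start with the flower given by $Y$ and a fragment that crosses it fully, and repeat this refinement for as long as possible.
\end{proof}

\section{Wheels and inflated \texorpdfstring{$K_{k,m}$}{Kkm}'s}\label{sec:wheels}

Throughout this section, $\sigma=\{(P_i,Q_i):i\in[m]\}$ is a splitting star of $\Sigma(G)$ that is interlaced by a fragment~$Y$. By \eqref{splitting}, $Y\notin\cF$, so $Y$ is not firm. We fix a saturated flower $\Phi$ for $Y$ as in Key Lemma~\ref{refine}. For each petal $C$, the set $C^*$ includes $Y$ or $Y^*$, so $|C^*|>k$.

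\begin{lemma}\label{locate}
\leavevmode
\begin{enumerate}
\item Every petal with more than $k$ vertices lies in some $P_i$.
\item For every $i$ there is a petal $C_{j(i)}$ with $P_i\se N[C_{j(i)}]$.
\item $Q_i^*$ meets $C_{j(i)}$, and $|N[C_{j(i)}]\sm P_i|\le k$. The map $i\mapsto j(i)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). Such a petal $C$ belongs to~$\cF$. By \eqref{splitting}, some $P_i$ includes $C$ or~$C^*$. It cannot include $C^*$, because $Y$ interlaces~$\sigma$.

(ii). Let $P:=P_i$, and assume without loss of generality that $P$ avoids~$Y^*$. As $|Y^*|>k$, the fragment $P^*$ meets~$Y^*$. Suppose that (ii) fails. By Observation~\ref{linear} we can merge $\Phi$ into a flower with four petals such that
\[Y=C_1\cup L_2\cup C_2,\qquad Y^*=C_3\cup L_4\cup C_4,\]
and $P$ meets both $L_1\cup C_1$ and $C_2\cup L_3$. The arc $F:=C_4\cup L_1\cup C_1$ splits~$P$. Since $P$ is firm, $F$ does not split~$P^*$. Reflecting the flower if necessary, we may assume that $P^*$ avoids $F^*=C_2\cup L_3\cup C_3$.

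Suppose that $P^*$ meets~$C_1$. Since $P$ meets $F^*\se C_1^*$, and $p(L_4)=0$, equation \eqref{eq} gives
\[p(Z)+p(L_1)+p(L_2)=s(C_1)\le s(F)=p(Z)+p(L_2).\]
So $P$ avoids $L_1$, and hence meets~$C_1$. Both $P$ and $P^*$ also meet $C_1^*$, which contradicts the firmness of~$P$.

Therefore $P^*\cap Y\se L_2$. By \eqref{ineq} for $Y$, and since $\bp(L_3)=0$,
\[|Y\sm P|=s(Y)+\bp(L_2)\le\bp(Z)+\bp(L_1)+\bp(L_2)\le k.\]
This contradicts that $Y$ interlaces~$\sigma$.

(iii). Let $C:=C_{j(i)}$. The fragments $P_i^*$, $Q_i$ and $C^*$ all avoid~$P_i$. They all meet $P_i^*$, since $P_i^*\se Q_i$ and $|C^*|>k$. By the Union Lemma, $P_i\cap Q_i^*\cap C\ne\emptyset$. If $|C|>k$, then (i) now forces $C\se P_i$. So $|C|\le|P_i|$ in any case, and $|N[C]\sm P_i|=|C|+k-|P_i|\le k$. This leaves no room in $N[C]$ for a second set $P_{i'}$.
\end{proof}

\begin{lemma}\label{spread}
Assume that $\sigma$ is not narrow. Let $i\in[m]$ and $j:=j(i)$. Then $P_i^*$ meets both $D(j+1,b)$ and $D(b,j)$ for some $b\notin\{j,j+1\}$.
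\end{lemma}
\begin{proof}
Otherwise, Observation~\ref{linear} gives a petal $C$ with $P_i^*\cap C_j^*\se N[C]$. Then
\[V\sm P_i\se N(P_i)\cup(N[C_j]\sm P_i)\cup N(C)\cup C.\]
Each of the first three sets has at most $k$ vertices. The petal $C$ has at most $k$ vertices or lies in some $P_{i'}$. So $\sigma$ is narrow.
\end{proof}

Let $O$ be the cycle on $\Z_n$ in which the edge $e_j$ joins $j-1$ to~$j$.

\begin{keylemma}\label{cycle}
Assume that $\sigma$ is not narrow. Let $(X_i)$ be a trimming of $\sigma$, and put $B:=V\sm\bigcup_iX_i$. Then $Z\se B$, and $G[B\sm Z]$ has a cycle-decomposition over $O$ such that:
\begin{enumerate}
\item every adhesion-set has size $\ell$, and every bag has at most $k$ interior vertices;
\item the bag of $j$ includes $(B\cap N[C_j])\sm Z$, and the bag of $j(i)$ includes $N(X_i)\sm Z$.
\end{enumerate}
\end{keylemma}
\begin{proof}
Fix $i$, let $j:=j(i)$, and take $b$ from Lemma~\ref{spread}. The fragment $X_i^*\supseteq P_i^*$ meets both $D:=D(j+1,b)$ and $D':=D(b,j)$, while $X_i\supseteq Q_i^*$ meets~$C_j$. The Convexity Lemma, applied to $X_i^*$, gives $L_b\se X_i^*$ and $Z\cap X_i=\emptyset$. So $N(X_i)\sm N[C_j]$ is the union of $R_i:=N(X_i)\cap D$ and $R_i':=N(X_i)\cap D'$. Both sets lie in~$B$. By \eqref{eq},
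\begin{equation}\label{trade}|R_i|=|X_i\cap L_{j+1}|\quad\text{and}\quad|R_i'|=|X_i\cap L_j|.\end{equation}
Every vertex of $R_i$ has a neighbour in $X_i\cap N(D)\se L_{j+1}$. Hence $R_i\se C_{j+1}\cup L_{j+2}$, and similarly $R_i'\se L_{j-1}\cup C_{j-1}$.

For $v\in B\sm Z$, let $O_v$ initially be the node $j$ if $v\in C_j$, and the edge $e_j$ with its ends if $v\in L_j$. Adjacent vertices receive intersecting paths. Then, for each $i$, extend $O_v$ by the edge $e_{j(i)+1}$ if $v\in R_i$, and by the edge $e_{j(i)}$ if $v\in R_i'$. Each $O_v$ gains at most one new edge at either end, so it remains a path since $n\ge4$. Now (ii) holds.

Only sets $X_i$ with $j(i)\in\{j-1,j\}$ can meet~$L_j$. The adhesion-set of $e_j$ arises from $L_j$ by replacing $X_i\cap L_j$ with $R_i$ if $j(i)=j-1$, and with $R_i'$ if $j(i)=j$. These replacements lie in the disjoint sets $C_j\cup L_{j+1}$ and $L_{j-1}\cup C_{j-1}$. So the adhesion-set has size $\ell$ by~\eqref{trade}.

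The interior vertices of the bag of $j$ lie in $B\cap C_j$. If $|C_j|>k$, then $C_j\se P_i$ for some $i$, and $B\cap C_j\se P_i\sm Q_i^*$ has at most $k$ vertices by Key Lemma~\ref{nested}.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Unbreakable torsos}\label{sec:second}

Let $k\ge3$ and $r:=\lfloor(k-1)/2\rfloor$, so that $q_k=2r-1$.

\begin{proof}[Proof of Theorem~\ref{sharp}(i)]
Let $G$ be $(k,k)$-unbreakable with $|G|>4k$. Call a fragment \emph{small} if it has at most $k$ vertices. If $F,F'$ are small and $|N(F\cup F')|\le k$, then $|(F\cup F')^*|>k$, so $F\cup F'$ is a small fragment. Hence distinct inclusion-maximal small fragments $F,F'$ satisfy $|N(F\cup F')|>k$. By the Union Lemma, they are disjoint.

Let $P_1,\dots,P_m$ be the maximal small fragments with at least $2r$ vertices. Put
\[Q_i:=P_i^*\cup\bigcup_{j\ne i}P_j\quad\text{and}\quad\partial_{ij}:=P_i\cap N(P_j).\]
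From $k<|N(P_i\cup P_j)|\le2k-|\partial_{ij}|-|\partial_{ji}|$ we see that the smaller of $\partial_{ij},\partial_{ji}$, say $\partial_{ij}$, has at most $r<|P_i|$ vertices. Lemma~\ref{hall}, applied to $P_i$ and $\partial_{ji}$, then gives $|\partial_{ji}|=|\partial_{ij}|\le r$. Applied to the subsets of $\partial_{ji}$, it yields a perfect matching between $\partial_{ij}$ and $\partial_{ji}$ via Hall's theorem. Applied to $\partial_{ji}\cup\partial_{j'i}$, which has at most $2r\le|P_i|$ vertices, it shows that $\partial_{ij}$ and $\partial_{ij'}$ are disjoint for $j\ne j'$. So the union of these matchings over all $j\ne i$ witnesses that $(P_i,Q_i)$ is a matched $k$-separation.

The pairs $(P_i,Q_i)$ form a star, and we made no choices in defining it. With their reverses they define a star-shaped mixed-tree-decomposition. The torso at the $i$th leaf has at most $|V\sm Q_i|\le|N[P_i]|\le2k$ vertices.

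The central torso is $k$-connected or a $K_k$. Let $(W,W')$ be one of its $k$-separations, and take $Y$ from Key Lemma~\ref{torso}(iii). We may assume that $Y$ is small. Since $Y\sm P_i\ne\emptyset$ for all $i$, the maximal small fragment including $Y$ is none of the~$P_i$. Hence $|W|\le|Y|\le2r-1$.
\end{proof}

\section{A cactus-decomposition with linear error}\label{sec:cactus}

Following \cite{BCKP}, a \emph{cactus-decomposition} is defined like a tree-decomposition, but over a connected graph whose cycles are pairwise disjoint and some of whose nodes are marked as \emph{$P$-nodes}. Consider a cut of this graph that is empty, or consists of a bridge, of two edges of a cycle, or of edges at one $P$-node. If $A,A'$ are the unions of the bags on its two sides, then the cut \emph{displays} the separation $(V\sm A',V\sm A)$, of order $|A\cap A'|$. Here we allow empty sides; the empty cut displays $(\emptyset,V)$ and $(V,\emptyset)$.

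The \emph{edit-distance} of two separations $(Y,Y')$ and $(D,D')$ is $\max\{|Y\triangle D|,|Y'\triangle D'|\}$. We call $|Y\cap D'|+|Y'\cap D|$ their \emph{disagreement}. For separations of order at most $k$, the edit-distance exceeds the disagreement by at most~$2k$.

\begin{lemma}\label{approx}
Consider a saturated flower and a fragment $P$ with $|P|,|P^*|>3k$. Assume that for no petal $C$ does $N[C]$ include $P$ or~$P^*$. Then $(P,P^*)$ has disagreement at most $k$ with some $(D,D^*)$, where $D$ is an arc if $\ell\ge1$, and a union of some but not all petals if $\ell=0$.
\end{lemma}
\begin{proof}
For every petal $C$, the fragment $P$ splits $C^*$, and so it does not split~$C$. If $\ell=0$, let $D$ be the union of the petals that meet~$P$. From now on let $\ell\ge1$.

Suppose that $P$ meets no petal. As $|P|>|Z|+6\ell$, it meets at least seven links. Let $F$ be an arc with at most two petals that meets~$P^*$. Then $P$ meets at least four links inside~$F^*$. By the Convexity Lemma, two consecutive links inside $F^*$ lie in $P$, and $Z$ avoids~$P^*$. The petal $C$ between these links has $s(C)=0$ by~\eqref{ineq}. As $C$ has a neighbour in $P$, it meets $P$, a contradiction.

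So $P$ meets a petal $C_a$, and likewise $P^*$ meets a petal $C_b\ne C_a$. Treat the indices as integers with $a<b<a+n$. The Convexity Lemma, applied in $C_b^*$ and in $C_a^*$, gives:
\begin{itemize}
\item if $a<j<b$ and $P$ meets $D(j,b)$, then $L_j\se P$;
\item if $a<j<b$ and $P^*$ meets $C_j$, then $L_{j+1}\se P^*$.
\end{itemize}
Choose $j\in\{a+1,\dots,b\}$ maximal such that $P^*$ avoids $D(a,j)$. We claim that if $j<b$, then $P$ avoids $D(j,b)$. By maximality, $P^*$ meets $L_j$ or~$C_j$. In the first case the claim follows from the first item. In the second case $P$ avoids $C_j$ and $L_{j+1}$, and if $j+1<b$ it avoids $D(j+1,b)$ by the first item.

Choose a link in the same way on the other route from $C_a$ to~$C_b$. Let $D$ be the arc between the two chosen links that includes~$C_a$. Then $P^*\cap D=\emptyset$ and $P\cap D^*\se N(C_b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cactus}]
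\emph{Construction.}
Root the tree $T$ of $\cT(G)$. Consider a node $t$ with star $\sigma=\{(P_i,Q_i):i\in[m]\}$. Put $X_i:=P_i$ if the $i$th edge leads to the parent of~$t$, and $X_i:=Q_i^*$ otherwise. In the latter case $X_j\se Q_i=X_i^*$ for all $j\ne i$, so $(X_i)$ is a trimming. The fragments chosen at the two ends of an edge are the two sides of one $k$-separation. Hence the sets $B_t:=V\sm\bigcup_iX_i$ form an ordinary tree-decomposition, in which the $i$th edge at $t$ displays $(X_i,X_i^*)$.

Whenever $\sigma$ is interlaced and not narrow, fix a flower $\Phi$ as in Section~\ref{sec:wheels} and apply Key Lemma~\ref{cycle}. Replace $t$ with the cycle $O$, add $Z$ to all its bags, and attach the $i$th tree-edge at the node~$j(i)$. If $\ell=0$, delete the edges of $O$ and join its nodes to a new $P$-node with bag~$Z$. Since the bag of $j(i)$ includes $N(X_i)$, the result is a cactus-decomposition, and the edges of $T$ display the same separations as before. The separator of each new displayed separation lies in the union of $Z$ and two adhesion-sets, so it has size at most~$k$.

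Let $D$ be as in Lemma~\ref{approx} for~$\Phi$. Some cut separates the nodes $j$ with $C_j\se D$ from the other nodes of $O$ and displays a separation $(\hat D,\hat D')$. By Key Lemma~\ref{cycle}(ii) and Lemma~\ref{locate}(ii), the bags on its two sides cover $D$ and $D^*$, respectively. Thus
\begin{equation}\label{hat}\hat D\se D\cup N(D)\quad\text{and}\quad\hat D'\se D^*\cup N(D).\end{equation}

\emph{Approximation.}
Suppose for a contradiction that some $k$-separation $(Y,Y^*)$ has disagreement more than $5k$ with every displayed separation. In particular $|Y|,|Y^*|>5k$. We first note:
\begin{itemize}
\item[$(\dagger)$] If $(E,E')$ is displayed, $X\se E$, $X'\se E'$ and $|V\sm(X\cup X')|\le5k$, then $Y$ splits $X$ or~$X'$.
\end{itemize}
Indeed, otherwise we may assume that $X$ avoids~$Y^*$. As $|Y^*|>5k$, the set $X'$ meets $Y^*$, and so it avoids~$Y$. But then the disagreement with $(E,E')$ is at most~$5k$.

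Let $(P,Q)\in\Sigma(G)$. Its edge displays $(P,P^*)$ or $(Q^*,Q)$, and at most $2k$ vertices lie outside $Q^*\cup P^*$. By $(\dagger)$, $Y$ splits $Q^*$ or~$P^*$. Since $P$ and $Q$ are firm, $Y$ leaves one of them unsplit. Direct every edge of $T$ away from an unsplit side, and let $\sigma=\{(P_i,Q_i):i\in[m]\}$ be the star at a sink. Then $Y$ splits no~$P_i$.

Recall that $|P_i\sm X_i|\le k$. So $(\dagger)$, applied to $X_i,\emptyset$ and to $X_i,X_j$, shows that $\sigma$ is not narrow. If $|Y\sm P_i|\le k$ for some $i$, then $P_i$ meets $Y$ and avoids $Y^*$, so the disagreement with $(X_i,X_i^*)$ is at most~$2k$. The same argument applies to~$Y^*$. Hence $Y$ interlaces~$\sigma$, and the construction has fixed a flower $\Phi$ for~$\sigma$.

By Lemma~\ref{locate}(i), a subset of $N[C]$ for a petal $C$ has at most $2k$ vertices, or at most $k$ vertices outside some~$P_i$. So neither $Y$ nor $Y^*$ is such a subset. Lemma~\ref{approx} gives a separation $(D,D^*)$ whose disagreement with $(Y,Y^*)$ is at most~$k$. By \eqref{hat}, the disagreement of $(Y,Y^*)$ with $(\hat D,\hat D')$ is at most $2k$, a contradiction.

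So every $k$-separation has disagreement at most $5k$, and hence edit-distance at most $7k$, with some displayed separation.
\end{proof}

\section{Appendix: Graphs that cannot be cut canonically}

\begin{proof}[Proof of Theorem~\ref{sharp}(ii)]
Let $r:=\lfloor(k-1)/2\rfloor$ and $c:=k-2r\in\{1,2\}$, and let $n>4k$. For each $j\in\Z_n$ take a clique $X_j=A_j\cup\{x_j\}\cup B_j$ on $2r-1$ vertices, where $|A_j|=|B_j|=r-1$. Its \emph{left port} is $A_j\cup\{x_j\}$ and its \emph{right port} is $B_j\cup\{x_j\}$. Join the right port of $X_j$ completely to the left port of $X_{j+1}$. Add a clique $K$ that is partitioned into $c$-sets $T_j$, and join $T_j$ completely to~$X_j$. Call this graph~$G$. Rotations of $\Z_n$ induce automorphisms of $G$, and so do reflections, which exchange the sets $A_j$ with the sets~$B_j$.

\emph{The fragments of $G$.}
Every separation of order at most $k$ has a side that avoids~$K$. Let $F$ be a component of that side. It meets consecutive cliques $X_a,\dots,X_b$, and at most $k$ of them, since $T_a,\dots,T_b\se N(F)$. If $F$ meets the left port of $X_a$, then $N(F)$ includes the right port of $X_{a-1}$; otherwise it includes the left port of~$X_a$. The same holds at the other end, and the two ports found in this way are disjoint. Thus $|N(F)|\ge2r+c(b-a+1)$. It follows that $G$ is $k$-connected and that $a=b$. All components of the side have the same neighbourhood, so they lie in the same clique $X_a$, and $F$ is the entire side.

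If $F$ meets $h\in\{1,2\}$ ports of $X_a$, then $k=|N(F)|=2r-1-|F|+c+hr$, so $|F|=hr-1$. Therefore every $k$-separation has a side of the form $X_a$, $A_a$ or $B_a$, where the last two require $r\ge2$.

\emph{$G$ is none of the listed graphs.}
The fragment $X_a$ has $q_k$ vertices, so $G$ is not $(q_k-1,k)$-unbreakable. The clique $K$ has more than $4k$ vertices. Cliques in an inflated $K_{k,m}$ have at most $2k$ vertices. Cliques in a $k$-wheel have at most $4k$ vertices, because they lie in the union of $Z$ and two bags: among pairwise intersecting subpaths of a cycle, each contains an end of a fixed inclusion-minimal one.

\emph{$G$ cannot be cut.}
Suppose that $(P,Q)$ lies in an automorphism-invariant nested set of matched $k$-separations, say with $|P|\le|Q|$. Since $|G|>8k$, we have $|Q|>3k$. As $|N(P)|\le k$, the set $P$ is a fragment with $|P^*|>2k$. So $P$ is $X_a$, $A_a$ or $B_a$ for some~$a$. By nestedness and the sizes of the sides, every image $P'\ne P$ of $P$ under an automorphism lies in~$Q$.

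If $P=X_a$, then $Q$ includes $X_{a-1}$ and $X_{a+1}$, so $P$ has at least $2r>|P|$ neighbours in~$Q$. If $P=A_a$, then $Q$ includes $B_{a-1}$ and $B_a$, so $P$ has at least $2(r-1)>|P|$ neighbours in~$Q$. The case $P=B_a$ is symmetric. In each case no matching of $P$--$Q$ edges covers all these neighbours, a contradiction.
\end{proof}

\end{document}
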